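# Diffusions with Measurable Coefficients and a One-Sided Condition on the Drift: Hölder Continuity, Liouville Property, and Exponential Ergodicity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study uniformly elliptic operators in nondivergence form with measurable coefficients. The Krylov–Safonov Hölder estimate is shown to hold with constants that depend on the drift $b$ only through $\kappa(R)=\sup_{|x-y|\le R}\langle b(x)-b(y),x-y\rangle$. In particular it is uniform over all dissipative drifts. The Liouville property follows whenever $\kappa$ is bounded, which removes the Cordes type, continuity and smallness hypotheses from a theorem of Priola and Wang. The growth $\kappa(R)=O((\log\log R)^p)$ is allowed for every $p<1$, and an example rules out $p=1$. We also obtain strong Feller estimates and rates of exponential ergodicity that do not depend on the size of the drift.

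**Running Title.** Hölder Estimates under a One-Sided Condition on the Drift

**Mathematics Subject Classification.** 35B53, 35B65, 35K10, 60J35, 60J60.

## 1 Introduction

Let $d\ge1$, let $b$ be a Borel vector field on $[0,\infty)\times\mathbb R^d$, and let $a$ be a Borel field of symmetric matrices with $\lambda I\le a\le\Lambda I$. Our subject is the diffusion
$$dX(t)=b(t,X(t))\,dt+\sqrt{2a(t,X(t))}\,dW(t)\tag{1.1}$$
and its backward equation
$$\partial_tu+\mathcal Au=0,\qquad \mathcal Au:=\operatorname{tr}(aD^2u)+\langle b,Du\rangle .\tag{1.2}$$
There are two classical ways to estimate the modulus of continuity of a bounded solution of (1.2).

The first is the theorem of Krylov and Safonov [8]. It asks for no regularity of $a$, but its constants depend on the size of $b$. Boundedness of $b$ can be replaced by critical integrability [15]. One can also move along an integral curve of $b$, as in [4, 7], so that only the oscillation of $b$ matters. All these conditions are two-sided. They degenerate when $b$ contains a stiff restoring force or a fast rotation.

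The second way is coupling by reflection [11, 5], or its analytic counterpart, the method of Ishii and Lions [6]. Here the drift enters only through an upper bound on $\langle b(t,x)-b(t,y),x-y\rangle$, and dissipative drifts of any size are harmless. Priola and Wang [13] and Porretta and Priola [12] developed this approach for rough and unbounded coefficients. The price is a restriction on the oscillation of $a$. For example, the Liouville theorem of Priola and Wang [14] assumes a continuity condition near the diagonal and requires
$$\limsup_{s\to\infty}\ \sup_{|x-y|=s}\langle b(x)-b(y),x-y\rangle$$
to lie below an explicit threshold. That threshold is positive only under a Cordes type condition, which forces $\Lambda/\lambda$ to be close to $1$.

Can one have a measurable $a$ with arbitrary ellipticity ratio together with a one-sided condition on $b$? To our knowledge this has remained open even for $b=-DV$ with $V$ convex, both for the Hölder estimate and for the Liouville property. The difficulty is that the Krylov–Safonov argument rests on the Lebesgue measure of parabolic cylinders. A dissipative drift can confine the diffusion to an arbitrarily thin part of a cylinder, and this part can change shape arbitrarily fast.

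Theorem 2.3 answers the question affirmatively. In place of two coupled points we follow $d+1$ points. They are carried by the drift, and a repulsion keeps the simplex that they span from collapsing. The simplex supplies a measure adapted to $b$, and the covering argument is run for that measure, one principal axis at a time. We slide paraboloids as in Cabré [2] and Savin [16]. The use of convex sets adapted to the operator goes back to Caffarelli and Gutiérrez [3].

We then turn to the Liouville property. Theorem 3.1 shows that any finite one-sided bound suffices, and that the bound may grow almost as fast as $\log\log|x-y|$. Example 3.3 shows that it may not grow like a large multiple of $\log\log|x-y|$. A factor $\log\log\log|x-y|$ separates the two results, and we do not know whether it can be removed.

Section 2 proves the Hölder estimate and Section 3 treats the Liouville property. Section 4 deals with the strong Feller property and exponential ergodicity of (1.1). Two lemmas from Section 2 are proved in Appendix A.

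As for notation, $|\cdot|$ denotes the Euclidean norm of a vector, the operator norm of a matrix, or the Lebesgue measure of a set. We write $B_r$ for the closed ball of radius $r$ about $0$, and $L^{-T}$ for the inverse of the transpose of $L$. Unless stated otherwise, $C$ is a positive constant that depends only on $d,\lambda,\Lambda$ and may change from line to line. A *solution* of (1.2) is a continuous function in $W^{1,2}_{d+1,\mathrm{loc}}$ that satisfies the equation almost everywhere.

## 2 Hölder Continuity

**Assumption 2.1.** The matrix $a$ is Borel and symmetric, and $\lambda I\le a\le\Lambda I$ for constants $0<\lambda\le\Lambda$.

**Assumption 2.2.** The drift $b$ is Borel and locally bounded, and for every $R>0$
$$\kappa(R):=\sup\{\langle b(t,x)-b(t,y),x-y\rangle:\ t\ge0,\ |x-y|\le R\}<\infty .$$

Dividing a segment into $n$ equal parts gives $\kappa(nR)\le n^2\kappa(R)$, so finiteness for one $R$ is enough. Dissipative drifts have $\kappa\equiv0$, and adding one to $b$ never increases $\kappa$.

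**Theorem 2.3.** *Let Assumptions 2.1 and 2.2 hold, and let $u$ be a bounded solution of (1.2) in $(0,T)\times\mathbb R^d$. Then for $0<t<T$, $0<R\le\sqrt{T-t}$ and $x,y\in\mathbb R^d$,*
$$|u(t,x)-u(t,y)|\le2\Big(\frac{|x-y|}{R}\Big)^{\alpha(R)}\operatorname{osc}u,\qquad \alpha(R):=(2+\kappa(R))^{-C(2+\kappa(R))},\tag{2.1}$$
*where $C$ depends only on $d,\lambda,\Lambda$.*

Until the proof of the theorem we work in a normalized setting. The coefficients are smooth, $\gamma$ solves $\dot\gamma=b(t,\gamma)$, and
$$T_\rho:=\{(t,x):0\le t\le\rho^2,\ |x-\gamma(t)|\le\rho\}.$$
We put
$$\mathcal D:=\partial_t+\langle b,D\rangle,\qquad \mathcal L:=\mathcal D+\varepsilon\operatorname{tr}(aD^2),\qquad 0<\varepsilon\le\varepsilon_0,$$
and assume that
$$\langle b(t,x)-b(t,y),x-y\rangle\le1\quad\text{for }(t,x),(t,y)\in T_{R_0}.\tag{2.2}$$
Here $\varepsilon_0$ is small, $R_0$ is large, and both depend only on $d,\lambda,\Lambda$. The radius $R_0$ is fixed last, so that $T_{R_0}$ contains with room to spare the neighbourhoods of $\gamma$ used below. None of the constants in Lemmas 2.4–2.6 or Proposition 2.7 depends on it.

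The first lemma constructs the moving simplex. For a vector $m(t)$ and an invertible matrix $L_t$, write
$$G_t:=L_t^TL_t,\qquad y_\zeta(t):=m(t)+L_t\zeta,\qquad z(t,x):=L_t^{-1}(x-m(t)).$$

**Lemma 2.4.** *There are smooth functions $m$, $L$ and $\eta\ge1$ on $[0,3]$, with $L$ invertible, a vector field $v(t,x)$, and a constant $C_0=C_0(d)$ such that*
$$\int_0^3\eta\,dt\le C_0,\qquad |\dot G|\le C_0\eta,\qquad |y_\zeta-\gamma|\le C_0\quad(\zeta\in B_1).\tag{2.3}$$
*Moreover, in $T_{R_0}\cap\{t\le3\}$ and for every $\zeta\in B_1$,*
$$\mathcal D\big[L^T(x-m)\big]=v+\eta z,\tag{2.4}$$
$$\mathcal D\,\tfrac12|x-y_\zeta|^2\le C_0\eta-|v|-\eta\langle\zeta,z-\zeta\rangle.\tag{2.5}$$

*Proof.* Constants in this proof depend only on $d$. Let $\omega_0,\dots,\omega_d$ be the vertices of a regular simplex whose inscribed ball is $B_2$. Given $(t,m,L)$, define a vector $\beta$ and matrices $B,N$ by
$$\beta+B\omega_i=b(t,m+L\omega_i)\quad(0\le i\le d),\qquad N:=-\tfrac12(L^TB+B^TL).$$
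By symmetry, $\sum_{i<j}(\omega_i-\omega_j)(\omega_i-\omega_j)^T=\sigma I$ for some $\sigma>0$. Set
$$n_{ij}:=1+\langle N(\omega_i-\omega_j),\omega_i-\omega_j\rangle,\qquad \eta:=1+\frac1{2d\sigma}\sum_{i<j}n_{ij}=1+\frac{c_d+\operatorname{tr}N}{2d},$$
where $c_d=d(d+1)/(2\sigma)$. We solve
$$\dot m=\beta,\qquad \dot L=B+\eta L^{-T},\qquad m(0)=\gamma(0),\quad L_0=I.\tag{2.6}$$

Consider an initial time interval on which the solution exists and the vertices $y_{\omega_i}$ stay in $T_{R_0}$. There (2.2) gives $n_{ij}\ge0$, so $\eta\ge1$. A quadratic form is determined by its values on the edges of a simplex, so $|N|\le C\eta$. Since $\dot G=2\eta I-2N$, we obtain $|\dot G|\le C\eta$ and
$$\operatorname{tr}G_t+2d\int_0^t\eta\,ds=d+(4d+2c_d)t.$$
This bounds both $|L|$ and $\int\eta$.

Put $v:=L^T(b(t,x)-\beta)+B^T(x-m)$. Then (2.4) follows from (2.6). Applying (2.2) to $x$ and $y_{\omega_i}$ gives
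$$\langle b(t,x)-\beta,x-m\rangle-\langle\omega_i,v\rangle\le1+\langle N\omega_i,\omega_i\rangle .$$
The simplex contains $B_2$, so $\max_i\langle\omega_i,-v\rangle\ge2|v|$. Hence
$$\mathcal D\,\tfrac12|x-m|^2\le C\eta-2|v|.\tag{2.7}$$
Now (2.5) follows from (2.4), (2.7) and the expansion
$$\tfrac12|x-y_\zeta|^2=\tfrac12|x-m|^2-\langle\zeta,L^T(x-m)\rangle+\tfrac12\langle G\zeta,\zeta\rangle.$$

Integrating (2.7) along $\gamma$ gives $|m-\gamma|\le C$. Thus the vertices do not reach the lateral boundary of $T_{R_0}$. Finally,
$$\frac d{dt}\log\det L=\operatorname{tr}(L^{-1}B)+\eta\operatorname{tr}(L^{-1}L^{-T})\ge-\tfrac14\operatorname{tr}(B^TB).$$
The right side is bounded, so $L$ does not degenerate and the solution extends to $[0,3]$. $\square$

The passage from the vertices to their convex hull is a version of the transportation formula for enlargements of monotone operators [1]. The system (2.6) resembles the equations for the mean and covariance of a Gaussian approximation to a diffusion; see [9].

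Call a time $t$ *$K$-regular* if $\int_s^t\eta\le K(t-s)$ for all $s\in[0,t]$. Fix $K:=2C_0$, and let $\mathcal T$ be the set of $K$-regular times in $[2,3]$. The one-sided maximal inequality gives $|\mathcal T|\ge1/2$.

In the next three statements, $u$ is a smooth function with $u\ge0$ and $\mathcal Lu\le0$ in $T_{R_0}$. The first one moves a small value of $u$ towards a prescribed curve $y_\zeta$.

**Lemma 2.5.** *Let $H\ge1$, $t\in\mathcal T$, $\zeta\in B_1$, and $0<\delta\le r\le\varrho/2$ with $\varrho^2\le t$. Suppose that $u(t-\varrho^2,x)\le M$ for some $x$ with $|x-y_\zeta(t-\varrho^2)|\le H\varrho$. Then there is a point $(s_1,x_1)$ with*
$$t-2r^2\le s_1\le t-\tfrac12r^2,\qquad |x_1-y_\zeta(s_1)|\le\delta,\qquad u(s_1,x_1)\le(\varrho/\delta)^{C/\varepsilon}M,$$
*where $C$ depends also on $H$.*

The second one turns a single small value into a set of small values. Let $g_1(t)\le\dots\le g_d(t)$ be the eigenvalues of $G_t$, and put $g_0:=0$ and $g_{d+1}:=\infty$. Define
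$$\|\xi\|_{t,r}^2:=|\xi|^2+\frac{|L_t\xi|^2}{\varepsilon r^2},\qquad V(t,r):=r^2\,\big|\{\xi:\|\xi\|_{t,r}\le1\}\big| .$$

**Lemma 2.6.** *There is a constant $C_*=C_*(d,\lambda,\Lambda)\ge1$ with the following properties. Let $t\in\mathcal T$, $0<r\le1$ and $j\in\{0,\dots,d\}$ satisfy*
$$g_j(t)\le\varepsilon r^2,\qquad g_{j+1}(t)\ge\varepsilon^{-2}r^2.\tag{2.8}$$

*(i) If $t'\in\mathcal T$, $|t'-t|\le4r^2$ and $0<r'\le2r$, then $\|\cdot\|_{t,r}\le C_*\|\cdot\|_{t',r'}$.*

*(ii) Let $\zeta\in B_{1/4}$. Suppose that $u(s_1,x_1)\le M$, where $M>0$, $t-2r^2\le s_1\le t-r^2/2$ and $|x_1-y_\zeta(s_1)|\le\sqrt\varepsilon\,r$. Put*
$$u_j(s,\xi):=\min\big\{u(s,x):|x-y_\xi(s)|\le C_*\sqrt{g_j(s)}\big\}.$$
*Then the set*
$$Z:=\big\{(s,\xi)\in[t-\tfrac12r^2,t-\tfrac14r^2]\times B_1:\ \|\xi-\zeta\|_{t,r}\le C_*,\ u_j(s,\xi)\le C_*M\big\}$$
*has measure at least $V(t,r)/C_*$.*

Both lemmas are proved in Appendix A. They yield a weak Harnack inequality on $\Omega:=\mathcal T\times B_{1/4}$. Note that $\Omega$ and the curves $y_\zeta$ do not depend on $u$.

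**Proposition 2.7.** *If $\min_{T_1}u\le1$, then*
$$\big|\{(t,\zeta)\in\Omega:u(t,y_\zeta(t))>\varepsilon^{-C/\varepsilon}\}\big|<\tfrac12|\Omega| .$$

*Proof.* Fix $H:=1+C_0+4C_*\sqrt{1+C_0K}$. For $P=(t,\zeta)\in\Omega$ and $M\ge1$, let $\varrho(P,M)$ be the least $\varrho\in[0,\sqrt t]$ such that
$$u(t-\varrho^2,x)\le M\quad\text{for some }x\text{ with }|x-y_\zeta(t-\varrho^2)|\le H\varrho .$$
The hypothesis and (2.3) show that such a $\varrho$ exists. The function $\varrho(P,M)$ is lower semicontinuous in $P$ and nonincreasing in $M$. It vanishes exactly when $u(t,y_\zeta(t))\le M$.

Put $E_j(M):=\{P\in\Omega:\varrho(P,M)^2>g_j(t)\}$. Then $E_{d+1}(M)$ is empty, and $E_0(M)$ is the set where $u(t,y_\zeta(t))>M$. It therefore suffices to prove that, for $0\le j\le d$ and $M\ge1$,
$$|E_j(\varepsilon^{-C/\varepsilon}M)|<|E_{j+1}(M)|+\frac{|\Omega|}{2(d+1)}.\tag{2.9}$$
Let $M_k:=\varepsilon^{-kC'/\varepsilon}M$ for $k\ge0$, where $C'=C'(d,\lambda,\Lambda)$ is large. Define
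$$A_k:=\{(s,\xi)\in[0,3]\times B_1:u_j(s,\xi)\le M_k\},$$
$$S_k:=\{P\in\Omega:\varepsilon^{-3}g_j(t)<\varrho(P,M_k)^2\le g_{j+1}(t)\}.$$

**Step 1: a gain near each point of $S_k$.** Let $P=(t,\zeta)\in S_k$, $\varrho:=\varrho(P,M_k)$ and $r=r_P:=\varepsilon\varrho$. Then (2.8) holds. Apply Lemma 2.5 with $\delta=\sqrt\varepsilon\,r$, and then Lemma 2.6(ii). If $C'$ is large enough, we obtain a set $Z_P\subset A_{k+1}$ with $|Z_P|\ge V(t,r)/C_*$. It lies in
$$W_P:=\{(s,\xi):t-r^2\le s\le t,\ \|\xi-\zeta\|_{t,r}\le C_*\}.$$

We claim that $Z_P$ is disjoint from $A_k$. For $(s,\xi)\in Z_P$ we have $|G_s-G_t|\le C_0Kr^2$ and $t-s\ge r^2/4$. Therefore
$$|y_\xi(s)-y_\zeta(s)|+C_*\sqrt{g_j(s)}\le2C_*\sqrt{1+C_0K}\,r\le H\sqrt{t-s}.$$
Since $t-s<\varrho^2$, the minimality of $\varrho$ gives $u_j(s,\xi)>M_k$.

**Step 2: covering.** By Vitali's selection procedure there is a countable disjoint subfamily of $\{W_P:P\in S_k\}$ such that every $W_{P'}$ meets a selected $W_P$ with $r_{P'}\le2r_P$. For such a pair, with $P'=(t',\zeta')$, we have $|t'-t|\le4r_P^2$. Lemma 2.6(i) then gives $\|\zeta'-\zeta\|_{t,r_P}\le C_*+C_*^2$. Summing over the selected points,
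$$|S_k|\le C\sum V(t,r_P)\le C\sum|Z_P|\le C\,|A_{k+1}\setminus A_k| .$$
Hence $\sum_k|S_k|\le C$. So there is an index $k\le C$ with $|S_k|<|\Omega|/(2(d+1))$.

**Step 3: conclusion.** For this $k$, let $P\notin S_k\cup E_{j+1}(M)$. Then $\varrho:=\varrho(P,M_k)$ satisfies $\varrho^2\le\varepsilon^{-3}g_j(t)$. If $\varrho>0$, Lemma 2.5 with $r=\varepsilon^2\varrho$ and $\delta=r/2$ gives
$$\varrho(P,M_{k+1})^2\le2\varepsilon^4\varrho^2\le g_j(t).$$
The same bound is trivial if $\varrho=0$. Thus $P\notin E_j(M_{k+1})$, and (2.9) follows. $\square$

*Proof of Theorem 2.3.* We begin in the normalized setting. Let $\mathcal Lu=0$ and $0\le u\le1$ in $T_{R_0}$. Replacing $u$ by $1-u$ if necessary, we may assume that $u(t,y_\zeta(t))\ge1/2$ on at least half of $\Omega$. Put $\theta:=\frac14\varepsilon^{C/\varepsilon}$, with $C$ from Proposition 2.7. That proposition, applied to $u/\theta$, shows that $\min_{T_1}u>\theta$. So every smooth solution of $\mathcal Lu=0$ satisfies
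$$\operatorname{osc}_{T_1}u\le(1-\theta)\operatorname{osc}_{T_{R_0}}u.\tag{2.10}$$

Now let $u$ be as in the theorem, and suppose first that $a$ and $b$ are smooth. Take $\varepsilon:=\varepsilon_0/(2+\kappa(R))$. The function $(s,x')\mapsto u(t+\varepsilon s,x')$ solves an equation with coefficients $\varepsilon a$ and $\varepsilon b$. Let $\gamma$ be the integral curve of the new drift with $\gamma(0)=x$. The inequality in (2.2) holds in $T_{R/2}$, and it is invariant under parabolic scaling. Iterating (2.10) gives
$$|u(t,x)-u(t,y)|\le e^{-n\theta}\operatorname{osc}u\qquad\text{if }|x-y|\le\tfrac12RR_0^{-n}.$$
This implies the inequality in (2.1) with exponent $\theta/\log R_0$, and hence with every smaller positive exponent. For a suitable $C$ we have $\alpha(R)\le\theta/\log R_0$. Only the values of $u$ in the tube have been used.

In the general case, let $a_n,b_n$ be mollifications of $a,b$ in $(t,x)$. Mollification preserves $\lambda,\Lambda$ and does not increase $\kappa(R)$. Since
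$$\langle b_n(s,x')-b_n(s,0),x'\rangle\le\kappa(R)(1+|x'|/R)^2,$$
the corresponding tubes all lie inside one cylinder $\mathcal C\Subset(0,T)\times\mathbb R^d$. Let $u_n$ solve $\partial_tu_n+\mathcal A_nu_n=0$ in $\mathcal C$, with $u_n=u$ on the terminal and lateral boundary. Then $\operatorname{osc}u_n\le\operatorname{osc}u$, and
$$(\partial_t+\mathcal A_n)(u-u_n)=(\mathcal A_n-\mathcal A)u\to0\quad\text{in }L^{d+1}(\mathcal C).$$
The $b_n$ are uniformly bounded on $\mathcal C$. The Aleksandrov–Krylov maximum principle [10, Chapter VII] therefore bounds $\sup_{\mathcal C}|u-u_n|$ by a fixed multiple of this $L^{d+1}$ norm. So (2.1) passes from $u_n$ to $u$. $\square$

**Remark 2.8.** Since $a$ is only measurable, Theorem 2.3 also applies to bounded $W^{1,2}_{d+1,\mathrm{loc}}$ solutions of $\partial_tu+F(t,x,D^2u)+\langle b,Du\rangle=0$, where $F$ is Borel and uniformly elliptic with $F(t,x,0)=0$. Indeed, such a function solves a linear equation of the form (1.2).

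## 3 Liouville Property

**Theorem 3.1.** *There is a constant $c_0=c_0(d,\lambda,\Lambda)>0$ with the following property. Let Assumptions 2.1 and 2.2 hold, and suppose that*
$$\liminf_{R\to\infty}\ \kappa(R)\,\frac{\log\log\log R}{\log\log R}<c_0.\tag{3.1}$$
*Then every bounded solution of (1.2) in $(0,\infty)\times\mathbb R^d$ is constant. In particular, for coefficients independent of time, every bounded $u\in W^{2,d+1}_{\mathrm{loc}}(\mathbb R^d)$ with $\mathcal Au=0$ is constant.*

*Proof.* Take $c_0:=1/(2C)$, with $C$ as in (2.1). By (3.1) there is a sequence $R_n\to\infty$ along which
$$C(2+\kappa(R_n))\log(2+\kappa(R_n))\le\tfrac12\log\log R_n.$$
Then $\alpha(R_n)\log R_n\ge\sqrt{\log R_n}\to\infty$. By (2.1), $u$ does not depend on $x$. The equation then gives $\partial_tu=0$. $\square$

**Remark 3.2.** Condition (3.1) holds whenever $\kappa$ is bounded, whatever the bound. This calls for a comment, because the smallness condition of [14] is described there as sharp for $d=1$.

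The borderline drifts on the line are odd, with $b(x)\sim\delta/x$ as $x\to\infty$ and $\delta>0$. For these, $(b(x)-b(y))(x-y)$ tends to $4\delta$ along the pairs $y=-x$. The supremum over all pairs is much larger. Fixing $x$ with $b(x)>0$ and letting $y\to-\infty$ shows that $\kappa(R)$ grows linearly. Such drifts therefore do not satisfy (3.1).

**Example 3.3.** For $d\ge2$ and $a=I$, there is a bounded drift, independent of time, for which $\kappa(R)=O(\log\log R)$ and $\mathcal A$ has a nonconstant bounded harmonic function. It is enough to treat $d=2$, since further coordinates can be given zero drift.

Write $x=(s,y)$, let $s_0$ be large, and put
$$\ell(s):=4\log\log s,\qquad \varphi:=\frac y{\sqrt s}-\sqrt\ell,\qquad U_+:=\{s>s_0,\ |\varphi|<\sqrt\ell\}.$$
Let $U_-$ be the mirror image of $U_+$ in the $s$-axis. In $U_+$ set $b_1:=1+16\ell/s$, and define $b_2$ by the requirement
$$\mathcal A\varphi=-2\varphi|D\varphi|^2.$$
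As $s\to\infty$ in $U_+$, we have $|D\varphi|^2=(1+o(1))/s$, $|\partial_s\varphi|\le(1+o(1))\sqrt\ell/s$ and $\Delta\varphi=O(\sqrt\ell/s^2)$. Hence $|b_2|\le4\sqrt{\ell/s}$. Define $b$ on $U_-$ by reflection. Elsewhere put $b(x):=2e_1-x/|x|$, with $b(0):=2e_1$.

We first estimate $\kappa$. Let $\nu:=2e_1-b$ and $h(x):=|x|-\langle\nu(x),x\rangle$. Then $|\nu|\le1$. Also $h=0$ outside $U_\pm$, and $0\le h\le26\ell$ in $U_\pm$. It follows that
$$\langle b(x)-b(x'),x-x'\rangle\le h(x)+h(x'),\qquad \Big|\nu(x)-\frac x{|x|}\Big|^2\le\frac{2h(x)}{|x|}.$$
Let $|x-x'|\le R$ with $R$ large. If $|x|,|x'|\le2R^3$, the first inequality gives the bound $O(\log\log R)$. Otherwise $|x|,|x'|\ge R^3$. Then the second inequality and the monotonicity of $x/|x|$ give the bound $1$.

Next we construct the harmonic function. In $U_+$,
$$\mathcal Ae^{\varphi^2/2}=(1-\varphi^2)e^{\varphi^2/2}|D\varphi|^2\le2/s.$$
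The function $f(s):=(\log s)^{-2}$ satisfies $f''+f'(b_1+2\varphi\,\partial_s\varphi)\le0$, and $\mathcal A(1/\log s)\le-f/(2s)$. Therefore
$$\Psi:=fe^{\varphi^2/2}+\frac4{\log s}\quad\text{satisfies}\quad\mathcal A\Psi\le0\ \text{ in }U_+.$$
Moreover, $\Psi$ is bounded below by a positive constant on $\partial U_+$, and $\Psi\to0$ along the curve $\{\varphi=0\}$. By optional stopping, the probability that the solution of (1.1) ever leaves $U_+$ tends to $0$ as its starting point goes to infinity along this curve. The same holds for $U_-$. Thus
$$u(x):=\mathbb P_x\{X(t)\in U_+\text{ for all large }t\}$$
has supremum $1$ and infimum $0$. It is invariant under the transition semigroup, which is strong Feller. By the strong Markov property it coincides in each ball with the solution of the Dirichlet problem. So $u\in W^{2,p}_{\mathrm{loc}}$ for all $p<\infty$, and $\mathcal Au=0$.

**Remark 3.4.** Example 3.3 and the proof of Theorem 3.1 show that (2.1) is false with $\alpha(R)=ce^{-c\kappa(R)}$ when $d\ge2$ and $c>0$ is small. So the bound $\log(1/\alpha)=O(\kappa\log\kappa)$ is optimal up to the factor $\log\kappa$.

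## 4 Strong Feller Property and Exponential Ergodicity

**Assumption 4.1.** Assumptions 2.1 and 2.2 hold, the coefficients do not depend on time, and $a$ is continuous.

Continuity of $a$ serves only to define the process, and its modulus enters none of the estimates. Assumption 2.2 gives $\langle b(x),x\rangle\le\mathrm{const}\,(1+|x|^2)$. So (1.1) has a nonexplosive weak solution, unique in law, with a Feller semigroup $P_t$ [17, Chapter 10]. We write $\|\mu-\mu'\|_{\mathrm{Var}}:=\sup_A|\mu(A)-\mu'(A)|$.

**Proposition 4.2.** *Under Assumption 4.1, for $0<R\le\sqrt t$,*
$$\|P_t(x,\cdot)-P_t(y,\cdot)\|_{\mathrm{Var}}\le2\big(|x-y|/R\big)^{\alpha(R)}.$$

*Proof.* Let $f$ be continuous with $0\le f\le1$, and let $T>t$. By the $L^p$ theory for continuous $a$ [10, Chapter VII] and Itô's formula, $u(s,x):=P_{T-s}f(x)$ is a solution of (1.2). Apply Theorem 2.3 at time $T-t$, and take the supremum over $f$. $\square$

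**Theorem 4.3.** *Let Assumption 4.1 hold. Suppose that for some $\kappa_0\ge0$ and $\vartheta>0$,*
$$\langle b(x)-b(y),x-y\rangle\le\kappa_0-\vartheta|x-y|^2\quad\text{for all }x,y.$$
*Then $P_t$ has a unique invariant probability measure $\pi$, and*
$$\|P_t(x,\cdot)-\pi\|_{\mathrm{Var}}\le Ce^{-\vartheta t/C}\int\big(1+\sqrt\vartheta\,|x-y|\big)\,\pi(dy)<\infty,$$
*where $C$ depends only on $d,\lambda,\Lambda,\kappa_0$.*

*Proof.* By scaling we may take $\vartheta=1$. Constants in this proof may depend on $\kappa_0$. For independent solutions $X,Y$ started at $x,y$, with $r:=|x-y|$, Itô's formula gives
$$\mathbb E|X(t)-Y(t)|^2\le e^{-2t}r^2+\kappa_0+2d\Lambda.\tag{4.1}$$

For bounded Borel $f$, put $[f]:=\sup_{x,y}|f(x)-f(y)|/(1+|x-y|)$, and suppose that $[f]\le1$. By (4.1), the $L^2$ norm of $f-P_tf(x)$ is at most $C(1+e^{-t}r)$ under both $P_t(x,\cdot)$ and $P_t(y,\cdot)$. Since $\kappa(R)\le\kappa_0$ for all $R$, Proposition 4.2 and the Cauchy–Schwarz inequality give, for a fixed $\alpha>0$,
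$$|P_tf(x)-P_tf(y)|\le C(1+e^{-t}r)\min\{1,(r/\sqrt t)^{\alpha/2}\}.$$
Thus $[P_tf]\le C$ for all $t$. Treating $r\le t^{1/4}$ and $r>t^{1/4}$ separately, we also find $t_0\le C$ with $[P_{t_0}f]\le1/2$. Hence $[P_tf]\le Ce^{-t/C}[f]$.

Finally, Itô's formula shows that $\sup_t\mathbb E|X(t)|^2<\infty$. The Krylov–Bogoliubov argument then gives an invariant $\pi$ with finite second moment. Integrating the bound on $P_tf(x)-P_tf(y)$ against $\pi(dy)$ gives the estimate, and uniqueness follows from it. $\square$

## Appendix A Proofs of the Two Local Lemmas

The relations (2.4), (2.5) and $|\dot G|\le C_0\eta$ are unchanged by the scaling
$$(t,x,m,L)\mapsto(t/r^2,\,x/r,\,m/r,\,L/r).$$
So are $\varepsilon$ and the notion of a regular time. We use this in both proofs.

*Proof of Lemma 2.5.* **Step 1: a regular time.** We have $\int_{t-2r^2}^t\eta\le2Kr^2$. By the maximal inequality there is $t'\in[t-r^2,t-r^2/2]$ with $\int_s^{t'}\eta\le8K(t'-s)$ for all $s\in[t-2r^2,t']$. For smaller $s$ the same bound follows from $t-s\le2(t'-s)$. So $t'$ is $8K$-regular.

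**Step 2: halving the scale.** We claim that for every large constant $H'$ and every $\rho\in(0,\sqrt{t'}]$,
$$\min_{|x-y_\zeta|\le H'\rho/2}u(t'-\rho^2/4,x)\le e^{C/\varepsilon}\min_{|x-y_\zeta|\le H'\rho}u(t'-\rho^2,x).\tag{A.1}$$
Here $C$ depends also on $H'$, and on each side $y_\zeta$ is evaluated at the same time as $u$.

Scale to $\rho=1$ and shift time, so that the two times become $0$ and $3/4$. Put
$$\zeta^*(s):=(G_s+I)^{-1}G_s\zeta\in B_1,\qquad w:=x-y_{\zeta^*(s)}(s).$$
Since $|L(G+I)^{-1}|\le1/2$ and $\dot\zeta^*=(G+I)^{-1}\dot G(G+I)^{-1}\zeta$, we have $|y_{\zeta^*}-y_\zeta|\le1/2$ and $|L\dot\zeta^*|\le C_0\eta$. Also
$$|\langle\zeta^*,z-\zeta^*\rangle|=|\langle L(G+I)^{-1}\zeta,w\rangle|\le|w|.$$
So (2.5) gives $\mathcal D\frac12|w|^2\le C\eta(1+|w|)$. Thus $q:=(1+|w|^2)^{1/2}$ satisfies $\mathcal Dq\le C_1\eta$, with $C_1=C_1(d)$.

Take $H'\ge6+16C_1K$, and set
$$\phi:=2+C_1\int_0^s\eta+(H'+1)\big(1-\tfrac43s\big)-q,\qquad \psi:=e^{As/\varepsilon}\phi^2.$$
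Then $\mathcal L\phi\ge-C$. On $\{\phi\ge0\}$ it follows that
$$e^{-As/\varepsilon}\mathcal L\psi\ge\frac A\varepsilon\phi^2-C\phi+2\varepsilon\lambda(1-q^{-2}).$$
Where $q\ge3/2$, the last term is at least $\varepsilon\lambda$. Where $q<3/2$, we have $\phi\ge1/2$. In both cases the right side is nonnegative for a large $A$ that does not depend on $\varepsilon$.

At $s=0$ we have $\psi\ge1$ on $\{|x-y_\zeta|\le H'\}$. At $s=3/4$ the set $\{\phi\ge0\}$ lies in $\{|x-y_\zeta|\le H'/2\}$, and $\psi\le e^{C/\varepsilon}$ on it. The maximum principle on $\{\phi\ge0\}$ now gives (A.1).

**Step 3: iteration.** Take also $H'\ge2H$. Put $\rho_0^2:=t'-t+\varrho^2\ge\frac34\varrho^2$ and $\rho_n:=2^{-n}\rho_0$. Apply (A.1) with $\rho=\rho_0,\rho_1,\dots$, and stop at the first $n$ with $H'\rho_n\le\delta$. This takes at most $C\log(\varrho/\delta)$ steps. It produces the required point at time $s_1=t'-\rho_n^2$. $\square$

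*Proof of Lemma 2.6.* Scale to $r=1$ and $M=1$, and write $\|\cdot\|$ for $\|\cdot\|_{t,1}$. Define the quadratic form
$$Q_s(w):=\varepsilon^{-1}\big\langle(G_s+\varepsilon^{-2}I)^{-1}L_s^Tw,\,L_s^Tw\big\rangle\le\varepsilon^{-1}|w|^2.$$

**Step 1: comparison of norms.** Suppose that $|G_s-G_t|\le4C_0K$. This holds for $s\in[t-2,t]$ and for $s=t'$. We claim that
$$C^{-1}\|\xi\|^2\le|\xi|^2+Q_s(L_s\xi)\le C\|\xi\|^2.\tag{A.2}$$
Indeed, $Q_s(L_s\xi)=\varepsilon^{-1}|(G_s+\varepsilon^{-2}I)^{-1/2}G_s\xi|^2$. For small $\varepsilon$, the matrices $G_s+\varepsilon^{-2}I$ and $G_t+\varepsilon^{-2}I$ are comparable within a factor $2$. Also $|(G_s-G_t)\xi|\le C|\xi|$. So it is enough to prove (A.2) for $s=t$. In that case it says that
$$1+\frac{g^2}{\varepsilon(g+\varepsilon^{-2})}\quad\text{and}\quad1+\frac g\varepsilon$$
are comparable for each eigenvalue $g$ of $G_t$, which follows from (2.8). Part (i) is a consequence of (A.2) with $s=t'$ and the bound $Q_s(w)\le\varepsilon^{-1}|w|^2$.

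From now on $s\in[t-2,t]$, so that $g_j(s)\le C$ and $g_{j+1}(s)\ge\frac12\varepsilon^{-2}$. Let $F^-$ be spanned by the first $j$ eigenvectors of $G_s$, and $F^+$ by the others. The splitting $L_sF^-\oplus L_sF^+$ is orthogonal, both for the Euclidean product and for $Q_s$. Superscripts $\pm$ denote components in $F^\pm$ for the variables $\zeta,\xi,z$, and components in $L_sF^\pm$ for the variables $x,y,w$. We have
$$Q_s(w)\ge Q_s(w^+)\ge|w^+|^2/(3\varepsilon).\tag{A.3}$$

**Step 2: sliding paraboloids.** Let $\mathcal V:=\{\zeta':\|\zeta'-\zeta\|\le1/4\}\subset B_{1/2}$. For $\zeta'\in\mathcal V$, put $w:=x-y_{\zeta'}(s)$ and
$$\Theta(s,x,\xi):=u(s,x)+Q_s(w)+\tfrac12|x-y_\xi(s)|^2.$$
Let $\mu(s,\zeta')\ge0$ be the minimum of $\Theta$ over $\xi\in B_1$ and over $x$ in the cross-section of the tube at time $s$. The function $\mu$ is Lipschitz. Taking $x=x_1$ and $\xi=\zeta$, and using (A.2), gives $\mu(s_1,\zeta')\le C_2$ for a constant $C_2$.

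Suppose that $\mu(s,\zeta')\le h$, where $1\le h\le1/(4\varepsilon)$, and let $(x,\xi)$ be a minimizer. Up to (A.6), constants do not depend on $h$. We have $Q_s(w)\le h$ and
$$|w^+|^2\le3\varepsilon h,\qquad |w^-|\le|x-y_\xi|+2\sqrt{g_j(s)}.\tag{A.4}$$
In particular $|w|^2\le Ch$. For the constant $h$ chosen below, $x$ is therefore well inside the tube. So $D_x\Theta=0$ and $D_x^2\Theta\ge0$ at the minimizer.

Minimality in $\xi$ means that either $\xi=z$, or $|\xi|=1$ and $G_s(z-\xi)=\tau\xi$ for some $\tau>0$. In both cases
$$\chi:=\langle\xi,z-\xi\rangle\ge0.$$

By (2.4), $\mathcal D(L^Tw)=\eta L^{-1}w+e$, where $|e|\le|v|+C\eta$. Let $n:=(G+\varepsilon^{-2}I)^{-1}L^Tw$. Then $|n|^2\le\varepsilon^3Q_s(w)$ and $\langle n,L^{-1}w\rangle\le\varepsilon^2|w|^2$. Hence
$$\begin{aligned}\mathcal D[Q_s(w)]&=\varepsilon^{-1}\big(2\langle n,\eta L^{-1}w+e\rangle-\langle\dot Gn,n\rangle\big)\\&\le2\varepsilon\eta|w|^2+2\sqrt{\varepsilon h}\,(|v|+C\eta)+C_0\varepsilon^2h\eta\\&\le|v|+C\eta.\end{aligned}\tag{A.5}$$
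The term $|v|$ cancels against the one in (2.5). Since $\varepsilon|D^2Q_s|\le2$ and $\mathcal Lu\le0$, we get $\mathcal L\Theta\le C_3\eta-\eta\chi$ for a constant $C_3$. Wherever $\partial_s\mu$ exists, it equals $\partial_s\Theta$ at each minimizer. At such points,
$$0\le\varepsilon\lambda|D_x^2\Theta|+\chi\le C_3\eta-\partial_s\mu.\tag{A.6}$$

Fix $h:=C_2+2KC_3+1$, and require $\varepsilon_0\le1/(4h)$. By (A.6) and continuity, $\mu$ stays below $h$ on $[s_1,t]$. Moreover, since $\mu\ge0$,
$$\int_{s_1}^t(C_3\eta-\partial_s\mu)\,ds\le h.$$
Let $\mathcal G$ be the set of $(s,\zeta')\in[t-\frac12,t-\frac14]\times\mathcal V$ at which $\partial_s\mu$ exists and $C_3\eta-\partial_s\mu\le8h$. Chebyshev's inequality gives $|\mathcal G|\ge|\mathcal V|/8$.

**Step 3: location of the minimizers.** Let $(s,\zeta')\in\mathcal G$, and let $(x,\xi)$ be a minimizer. Then
$$u(s,x)\le h,\qquad \chi\le C,\qquad |D_x^2\Theta|\le C/\varepsilon.$$
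By (A.4) and the lower bound on $g_{j+1}(s)$, we have $|z^+-\zeta'^+|\le C\varepsilon\le1/4$. Thus $|z^+|\le3/4$.

If $\xi\ne z$, then $z=(I+\tau G_s^{-1})\xi$. In that case $|\xi^+|\le3/4$, so $j\ge1$ and $|\xi^-|^2\ge7/16$. It follows that
$$\chi=\tau\langle G_s^{-1}\xi,\xi\rangle\ge\frac{7\tau}{16g_j(s)},\qquad |x-y_\xi|^2=\tau\chi\le Cg_j(s).$$
If $\xi=z$, then $x=y_\xi$. In either case (A.4) gives $|w^-|\le C\sqrt{g_j(s)}$.

Put $\zeta'':=\zeta'^-+z^+\in B_1$. Then $x-y_{\zeta''}=w^-$ and $L_s(\zeta''-\zeta')=w^+$. By (A.2), $\|\zeta''-\zeta\|\le C$. So $(s,\zeta'')\in Z$ once $C_*$ is large.

**Step 4: the measure estimate.** If $j=d$, then $\zeta''=\zeta'$ and $\mathcal G\subset Z$. Let $j<d$, and fix $s$ and $\zeta'^-$. Take two points $(s,\zeta_1'),(s,\zeta_2')\in\mathcal G$ with this component. Let $\Theta_1,\Theta_2$ be the corresponding functions, and let $p_1,p_2$ be the components $x^+$ of minimizers. For $p\in L_sF^+$, define
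$$f_i(p):=\min\{\Theta_i(s,x,\xi):x^+=p\}-\mu(s,\zeta_i').$$
By Step 3 and the uniform continuity of $D^2u$, there is a $\delta_0>0$, independent of the two points, such that
$$0\le f_i(p)\le C\varepsilon^{-1}|p-p_i|^2\quad\text{for }|p-p_i|\le\delta_0.$$

The difference $\Theta_1-\Theta_2$ is an affine function of $x^+$ alone. So $f_1-f_2$ is affine, and by (A.3) its gradient has length at least $\frac2{3\varepsilon}|y_{\zeta_1'}-y_{\zeta_2'}|$. If $|p_1-p_2|<l\le\delta_0/2$, then $|f_1-f_2|\le C\varepsilon^{-1}l^2$ on the ball of radius $l$ about $p_1$. Letting $l\downarrow|p_1-p_2|$ gives
$$|y_{\zeta_1'}-y_{\zeta_2'}|\le C|p_1-p_2|\quad\text{whenever }|p_1-p_2|<\delta_0/2.$$

Thus the map $x^+=y_{\zeta''}^+\mapsto y_{\zeta'}^+$ is well defined and locally $C$-Lipschitz. It increases $(d-j)$-dimensional measure by a factor of at most $C$. Both $y^+_{\zeta''}$ and $y^+_{\zeta'}$ are images of $\zeta''^+$ and $\zeta'^+$ under the same affine map. So the slice of $\mathcal G$ at the given $(s,\zeta'^-)$ has measure at most $C$ times that of the slice of $Z$.

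Integrating over $\zeta'^-$ and then over $s$, we obtain
$$|Z|\ge\frac{|\mathcal G|}C\ge\frac{4^{-d}V(t,1)}{8C}.$$
This proves (ii). $\square$
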